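# Four minimal spheres or projective planes for every metric on $S^3$ and $\mathbb{RP}^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Riemannian $\mathbb{RP}^3$ contains either four embedded minimal projective planes, or one embedded minimal projective plane and four embedded minimal spheres. The same proof shows that every Riemannian $S^3$ contains four embedded minimal spheres, as conjectured by Yau. No genericity or curvature assumption is made.

## 1. Introduction

All metrics are smooth. Unless stated otherwise, surfaces are smooth, closed, connected and embedded. We write $|S|$ for area.

### Known results

Every Riemannian $\mathbb{RP}^3$ contains a minimal projective plane [BBEN], and it contains two if the Ricci curvature is positive [HK]. The best previous result is due to Li, Wang and Yao [LWY, Theorem 1.2]. If the metric is *bumpy or has positive Ricci curvature*, there are either four minimal projective planes, or one minimal projective plane and *two* minimal spheres.

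Yau [Y, Problem 89] conjectured that every Riemannian $S^3$ contains four minimal spheres. Simon and Smith [Sm] found one. After work of White [W2] and Haslhofer–Ketover [HK], Wang and Zhou [WZ1] found four when there is no degenerate stable minimal sphere. This covers bumpy metrics and metrics of positive Ricci curvature. In that setting they also found two minimal spheres inside a ball with stable minimal boundary [WZ1, Proposition 8.8]. For arbitrary metrics on $S^3$, the best previous bound is two [WZ2].

### New results

**Theorem A.** *Every Riemannian $\mathbb{RP}^3$ contains either*

1. *at least four minimal projective planes, or*
2. *a minimal projective plane and at least four minimal spheres.*

This removes the hypothesis on the metric from the theorem of Li–Wang–Yao. It also raises the number of spheres from two to four, which is new even for bumpy metrics. We do not decide whether the first alternative always holds.

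**Theorem B.** *Every Riemannian $S^3$ contains at least four minimal spheres.*

**Theorem C.**

1. *A Riemannian $3$-ball whose boundary is a strictly stable minimal sphere contains four minimal spheres in its interior. Hence an $S^3$ containing a strictly stable minimal sphere contains at least nine minimal spheres.*
2. *If a Riemannian $S^3$ contains a stable minimal sphere and any two of its minimal spheres intersect, then it contains infinitely many minimal spheres.*

### Method

The obstacle for general metrics is a degenerate stable surface $\Gamma$ whose nearby parallel surfaces have smaller area. Min-max may then return multiples of $\Gamma$. We show that, for every large odd $m$, such a surface forces a min-max value in
$$\big(m|\Gamma|,\ m|\Gamma|+C/m\big].$$
Finitely many arithmetic progressions cannot meet all these intervals. This scheme is modelled on Hingston's argument for closed geodesics [Hi].

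Spheres made of many sheets joined by alternating necks also appear in [WZ2]. Our family is local, and its neck radii are independent parameters. The strict lower bound comes from a degree argument and a quantitative inequality in thin slabs.

We also use Song's cores and cylindrical ends [So]. Our second new ingredient is that a core can be closed up by arbitrarily long caps while all four widths stay bounded.

## 2. Notation and quoted results

Let $M$ be $S^3$ or $\mathbb{RP}^3$, let $\pi:S^3\to M$ be the universal cover, and let $\iota$ be the antipodal map. Let $\mathcal S$ be the space of spheres in $M$ if $M=S^3$, and of projective planes in $M$ if $M=\mathbb{RP}^3$, with the smooth topology.

For $S\in\mathcal S$, the preimage $\pi^{-1}(S)$ is a sphere. We call the two components of its complement the *sides* of $S$. If $M=\mathbb{RP}^3$, then $\iota$ exchanges them.

For a minimal sphere $\Gamma$, let $\lambda(\Gamma)$ be the lowest eigenvalue of its stability operator, so that $\Gamma$ is stable exactly when $\lambda(\Gamma)\ge0$. For a minimal projective plane, $\lambda(\Gamma)$ denotes this eigenvalue on the two-sided double cover.

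### Sweepouts

If $M=S^3$, we also allow degenerate spheres, as in [WZ1, §7]. These are smooth images of $S^2$ that are points or one-dimensional graphs. Their sides are $\emptyset$ and $S^3$.

Let $\Phi$ be a continuous family of possibly degenerate elements of $\mathcal S$, parametrized by a finite cubical complex $X$. Suppose it is degenerate on a possibly empty subcomplex $Z$. The sides of the surfaces $\Phi(x)$, with the $L^1$ topology, form a double cover of $X$ with the section $\emptyset$ over $Z$. This defines a class $\alpha\in H^1(X,Z;\mathbb Z_2)$.

For $k\ge1$, call $\Phi$ a *$k$-sweepout* if $\alpha^k\ne0$. A $0$-sweepout is any nonempty family in $\mathcal S$. Put
$$L_k(g)=\inf_{k\text{-sweepouts }\Phi}\ \max_x|\Phi(x)|_g .$$

Let $k_*=4$ for $S^3$ and $k_*=3$ for $\mathbb{RP}^3$. The round spheres
$$S_a=\{x\in S^3:a_0+\langle a',x\rangle=0\},\qquad |a'|=1,\quad |a_0|\le1,\quad a\sim-a, \tag{2.1}$$
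form a $4$-sweepout of $S^3$, with $X/Z=\mathbb{RP}^4$. Those with $a_0=0$ project to a $3$-sweepout of $\mathbb{RP}^3$.

### Quoted theorems

The following hold for every metric.

**(T1) Relative min-max** ([WZ1, Theorem 7.2], [LWY, Theorem 5.2]). Let $X$ be a cube and let $\Phi:X\to\mathcal S$ be continuous. Let $W$ be the infimum of $\max_X|\Phi'|$ over all $\Phi'$ homotopic to $\Phi$ relative to $\partial X$. If $W>\max_{\partial X}|\Phi|$, then $W=\sum n_i|\Gamma_i|$, where the $n_i$ are positive integers and the $\Gamma_i$ are pairwise disjoint minimal spheres or projective planes.

**(T2) Multiplicity one** ([WZ1, Theorem 7.3], [LWY, Theorem 5.3 and Corollary 6.1]). The min-max value of the homotopy class of a $k$-sweepout, $k\ge1$, is positive and has the same form $\sum n_i|\Gamma_i|$, with $n_i=1$ whenever $\lambda(\Gamma_i)<0$. If $M=\mathbb{RP}^3$, one of the $\Gamma_i$ is a projective plane.

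For $\mathbb{RP}^3$, [LWY] states these results for the $\iota$-invariant lifts to $S^3$.

**(T3) Least area** ([BBEN]). If $M=\mathbb{RP}^3$, then $L_0$ is the area of a minimal projective plane.

**(T4) Compactness** ([CS], [W1]). Let $g_j\to g$ smoothly, and let $\Gamma_j$ be $g_j$-minimal spheres or projective planes of area at most $\Lambda$. A subsequence converges in Hausdorff distance to a $g$-minimal sphere or projective plane of area at most $\Lambda$.

**(T5) Isotopy minimization** ([MSY, Theorem 1 and §6]). Let $R$ be a compact orientable $3$-manifold with minimal boundary. Consider an area-minimizing sequence in an isotopy class of spheres in $\operatorname{int}R$, with positive infimum. A subsequence converges as varifolds to a disjoint union of minimal spheres and projective planes, with integer multiplicities. Each of these lies in $\operatorname{int}R$ or is a component of $\partial R$.

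**(T6) Maximum principle** ([SW], [W3]). Suppose that the support of a stationary integral $2$-varifold touches a two-sided minimal surface $L$ and, near $L$, lies on one side of it. Then $L$ is a connected component of the support.

We also need the usual Lusternik–Schnirelmann argument in the following form.

**Lemma 2.1.** *Let $B\subset M$ be a small geodesic ball. There is $c>0$ such that every $(k+1)$-sweepout, $k\geq 0$, restricts on some subcomplex of a subdivision to a $k$-sweepout whose surfaces all have area at least $c$ in $B$.*

*Proof.* Fix a lift $\tilde B$ of $B$. Let $f(x)\in[0,\frac12]$ be the smaller of the volume fractions of $\tilde B$ occupied by the two sides of $\Phi(x)$. After subdividing, write $X=X_1\cup X_2$ as a union of subcomplexes with $f>\frac18$ on $X_1$ and $f<\frac14$ on $X_2$. Then $Z\subset X_2$.

Over $X_2$, the side with the smaller fraction gives a section extending the given one over $Z$. Thus $\alpha$ lifts to $H^1(X,X_2)$. If $\alpha^k$ vanished in $H^k(X_1)$, then $\alpha^{k+1}$ would come from $H^{k+1}(X,X_1\cup X_2)=0$. Hence $\Phi|_{X_1}$ is a $k$-sweepout. The relative isoperimetric inequality in $\tilde B$ gives the area bound. ∎

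## 3. Collars and cores

### Collars

We recall the foliation used in [So, Lemma 11]. Let $\Gamma$ be a minimal sphere or projective plane in an orientable $3$-manifold containing only finitely many minimal spheres. Let $\Sigma$ be $\Gamma$ or its double cover, respectively, and let $f>0$ be a first eigenfunction on $\Sigma$.

If $\lambda(\Gamma)\ne0$, the normal graphs of $tf$ have mean curvature $t\lambda f+O(t^2)$.

If $\lambda(\Gamma)=0$, the implicit function theorem gives unique small functions $u_t=tf+O(t^2)$, with $u_t-tf\perp f$, whose graphs have mean curvature $c(t)f$. Here $c(0)=c'(0)=0$. By finiteness, $c(t)\ne0$ for small $t\ne0$.

In both cases the graphs form a foliation. Following its orthogonal trajectories gives coordinates on $\Sigma\times[-\tau,\tau]$ in which
$$g=\varphi^2dt^2+e^{w}\gamma_t,\qquad w=\partial_tw=0\ \text{ at }t=0, \tag{3.1}$$
where all the metrics $\gamma_t$ have the same area form $dA$. The leaves $\Sigma_t$ have mean curvature $\partial_tw/\varphi$. Thus $\partial_tw$ has a strict sign on each of $\{t>0\}$ and $\{t<0\}$, and
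$$|w|\le C|t|^3\qquad\text{if }\lambda(\Gamma)=0. \tag{3.2}$$
If $\Gamma$ is a projective plane, then $f$ is invariant under the deck involution $\iota$ of $\Sigma$. By uniqueness, the deck involution of the neighbourhood is $(x,t)\mapsto(\iota x,-t)$.

The two halves of this neighbourhood are the *collars* of $\Gamma$. For a projective plane they are identified with each other. A collar is *contracting* if $w$ increases with $|t|$, and *expanding* if $w$ decreases with $|t|$. If $\lambda(\Gamma)>0$, the collars are contracting.

### Cores

A *domain* is a compact Riemannian manifold $N$ with the following two properties.

- It is diffeomorphic to $M=S^3$ or $\mathbb{RP}^3$ with finitely many, possibly zero, disjoint balls removed.
- Its boundary spheres are minimal and have contracting collars of the form (3.1) in $N$.

Let $\mathcal M(N)$ be the set of minimal spheres and projective planes in $\operatorname{int}N$. A domain is a *core* if $\mathcal M(N)$ is finite and all collars of its members are expanding.

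**Lemma 3.1.** *If $N$ is a domain and $\mathcal M(N)$ is finite, there is a core whose interior is isometric to an open subset of $\operatorname{int}N$.*

*Proof.* If some member of $\mathcal M(N)$ has a contracting collar, cut along that member and keep the piece containing the collar. Since $S^3$ and $\mathbb{RP}^3$ are irreducible, this piece is again a domain. In particular, cutting along a projective plane gives a punctured $S^3$. The number of elements of $\mathcal M$ strictly decreases, so the process stops. ∎

**Lemma 3.2.** *In a core $N$, any two members of $\mathcal M(N)$ intersect.*

*Proof.* Suppose $\Gamma_1,\Gamma_2$ are disjoint. Join them by an arc in $\operatorname{int}N$ whose interior misses both. Cut along $\Gamma_1\cup\Gamma_2$, and let $R$ be the piece containing the arc. Its boundary consists of components of $\partial N$ and two spheres $S_1,S_2$ with expanding collars.

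Minimize area in the isotopy class of a sphere parallel to $S_1$. Every competitor separates $S_1$ from $S_2$. It therefore crosses every fibre of a fixed thin closed tube about the arc, and has a definite amount of area in that tube. So the limit in (T5) has a component $\Gamma$ that is not part of $\partial N$.

If $\Gamma$ is a sphere, it has an expanding collar in $R$. Choose an embedding $R\to R$, isotopic to the identity and equal to it away from $\Gamma$, that moves $\Gamma$ to a leaf of smaller area. Applying it to the minimizing sequence strictly lowers the limiting area, which is impossible.

So $\Gamma$ is a projective plane in $\mathcal M(N)$ disjoint from $\Gamma_1$ and $\Gamma_2$. Any two projective planes in $\mathbb{RP}^3$ intersect. This proves the lemma when one of $\Gamma_1,\Gamma_2$ is a projective plane. Applying that case to the pair $\Gamma,\Gamma_1$ proves it in general. ∎

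All three theorems will follow from the next one.

**Theorem 3.3.** *Let $N$ be a core diffeomorphic to a punctured $M$. Let $\mathcal F\subset\mathcal M(N)$ consist of the spheres if $M=S^3$, and of the projective planes if $M=\mathbb{RP}^3$. Then:*

1. *$\lambda(\Gamma)<0$ for every $\Gamma\in\mathcal F$;*
2. *$\mathcal F$ contains four surfaces with distinct areas.*

## 4. An inequality in thin slabs

Fix a closed Riemannian surface $\Sigma$ of area $A$, and give $\Sigma\times(-\rho,\rho)$ the product metric. Let $\Omega$ be an open subset with smooth relative boundary $S$ of finite area. In this section $S$ need not be closed or connected. Define
$$h(x)=\mathcal H^1\big(\Omega\cap(\{x\}\times(-\rho,\rho))\big)-\rho,\qquad 
\delta(h)=\rho^{-3}\max_{x\in\Sigma}\int_{B_\rho(x)}|h|\,dA .$$

**Lemma 4.1.** *There are $\theta\in(0,1)$ and $c>0$, depending only on $\Sigma$, such that for all sufficiently small $\rho$:*

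1. *if $\delta(h)\le2\theta$, then $|S|\ge A$;*
2. *if $\delta(h)=\theta$ and $\int h\,dA=0$, then $|S|\ge A+c\rho^2/|\log\rho|$.*

The scale $\rho^2/|\log\rho|$ is the one in the catenoid estimate [KMN]. Here it appears as a lower bound.

*Proof.* Let $E=\{|h|=\rho\}$, and write the outer unit normal of $S$ as $(\nu_x,\nu_t)$. The vertical segment over any $x\notin E$ meets $S$. By the area formula, the push-forward of $|\nu_t|\,dS$ to $\Sigma$ is at least $1_{\Sigma\setminus E}\,dA$.

For a vector field $Y$ on $\Sigma$, the divergence theorem gives $\int h\operatorname{div}Y=\int_S\langle Y,\nu_x\rangle$. So $h\in BV(\Sigma)$, and the push-forward of $|\nu_x|\,dS$ is at least the total variation measure $|Dh|$.

Let $\sigma$ be the push-forward of $dS$ minus $1_{\Sigma\setminus E}\,dA$. Then
$$\sigma\ge0,\qquad \sigma(\Sigma)=|S|-A+|E|.$$
For $0\le\omega\le1$ we have $\omega|\nu_x|+(1-\omega^2)|\nu_t|\le1$. Hence, for every Borel function $\omega:\Sigma\to[0,1]$,
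$$\sigma\ \ge\ \omega|Dh|-\omega^2dA\qquad\text{as measures.} \tag{4.1}$$

*Part 1.* Cover $\Sigma$ by discs of radius $\rho$ with overlap at most $K$, where $K$ is independent of $\rho$. We claim that, if $\theta$ is small, each such disc $B$ satisfies
$$\sigma(B)\ge2K|E\cap B|. \tag{4.2}$$

Suppose not. For $\rho/2\le s<\rho$, put
$$b(s)=|B\cap\{|h|>s\}|,\qquad y(s)=\int_s^\rho\sqrt{b}.$$
Then $0<|E\cap B|\le b(s)\le4\theta\rho^2\le|B|/2$. The coarea formula and the relative isoperimetric inequality in $B$ give
$$c_0\,y(s)\le\big|D(|h|-s)_+\big|(B),$$
with $c_0>0$ independent of $\rho$ and $\theta$.

The measure on the right is dominated by $|Dh|$. It is concentrated on a Borel set that differs from $\{|h|>s\}$ by a set of zero area. Taking $\omega$ to be the indicator of that set in (4.1), we get
$$c_0\,y\le\sigma(B)+b\le(2K+1)\,b=(2K+1)(y')^2\quad\text{a.e.}$$
Thus $(\sqrt y)'\le-c_1$, where $c_1=\frac12\sqrt{c_0/(2K+1)}$. It follows that $y(\rho/2)\ge c_1^2\rho^2/4$. On the other hand, the upper bound on $b$ gives $y(\rho/2)\le\sqrt\theta\,\rho^2$. This is a contradiction for small $\theta$, which proves (4.2).

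Summing (4.2) over the discs gives $|E|\le\sigma(\Sigma)/2$. Therefore
$$|S|-A\ge\tfrac12\sigma(\Sigma)\ge0. \tag{4.3}$$

*Part 2.* Choose $x_0$ with $\int_{B_\rho(x_0)}|h|=\theta\rho^3$, and put $\kappa=\rho/(\rho+\operatorname{dist}(x_0,\cdot))$. Since $h$ has mean zero, the gradient bound for the Green function of $\Sigma$ gives
$$|h(x)|\le C\int \operatorname{dist}(x,x')^{-1}\,d|Dh|(x')\quad\text{for a.e. }x.$$
Integrate this over $B_\rho(x_0)$, using $\int_{B_\rho(x_0)}\operatorname{dist}(x,x')^{-1}dA(x)\le C\rho\,\kappa(x')$. This gives the first of the following estimates, and the second is a direct computation:
$$\int\kappa\,d|Dh|\ge c_2\rho^2,\qquad\int\kappa^2\,dA\le C_2\rho^2|\log\rho| .$$
Take $\omega=c_2\kappa/(2C_2|\log\rho|)$ in (4.1). Then $\sigma(\Sigma)\ge c_2^2\rho^2/(4C_2|\log\rho|)$, and (4.3) finishes the proof. ∎

## 5. Min-max values just above multiples

**Proposition 5.1.** *Let $\Gamma\in\mathcal S$ be minimal in $(M,g)$. Suppose it has a neighbourhood $U$ satisfying (3.1) and $|w|\le C|t|^3$, with all collars expanding. Then there are $C_1,m_0$, depending only on $g|_U$, with the following property. For every odd $m\ge m_0$, there are pairwise disjoint minimal spheres or projective planes $\Gamma_i$ and positive integers $n_i$ such that*
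$$m|\Gamma|<\sum n_i|\Gamma_i|\le m|\Gamma|+C_1/m .$$

*Proof.* We work in $S^3$, with $\Sigma=\pi^{-1}(\Gamma)$ and $A=|\Sigma|$. Rescale $t$ and shrink $\tau$ so that $\varphi\ge2$ and $e^w\gamma_t\le4\gamma_0$.

Consider a tangent plane with unit conormal $(\nu_x,\nu_t)$ for the product metric $dt^2+\gamma_0$. The ratio of its $g$-area element to its product area element is
$$e^w\big(\nu_t^2+\varphi^2|\nu_x|^2_{e^w\gamma_t}\big)^{1/2}\ \ge\ e^w\ \ge\ e^{-C|t|^3}. \tag{5.1}$$

**Step 1: the family.** Write $m=2k+1$. Define a cube $Q$ of vectors $\xi=(\xi_{-k},\dots,\xi_k)$ and an index set $I$ as follows.

- If $M=S^3$, let $Q=[-1,1]^m$ and $I=\{-k,\dots,k\}$.
- If $M=\mathbb{RP}^3$, impose in addition $\xi_0=0$ and $\xi_{-i}=\xi_i$, and let $I=\{1,\dots,k\}$.

The parameter cube $X=Q\times[0,1/k]$ has dimension $|I|+1$.

Fix distinct points $p,q\in\Sigma$, with $q=\iota p$ if $M=\mathbb{RP}^3$. Fix $r_*>0$ such that the $\gamma_0$-discs of radius $2r_*$ about them are embedded and disjoint. Write $\xi_i^\pm=\max(\pm\xi_i,0)$. For $(\xi,d)\in X$ and small $\varepsilon\ge0$, set
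$$y_0=\xi_0,\qquad y_{\pm i}=y_{\pm(i-1)}\pm\big(d+\varepsilon+\xi^-_{\pm i}\big),\qquad r_{\pm i}=r_*\xi^+_{\pm i}+\varepsilon\qquad(1\le i\le k),$$
and put $t_i=\frac\tau2\tanh y_i$ for $|i|\le k$.

Take the $m$ leaves $\Sigma_{t_i}$. Join leaf $\pm(i-1)$ to leaf $\pm i$ by removing from both the disc of radius $r_{\pm i}$ about $p$ or $q$, and inserting the vertical tube over its boundary circle. The centres alternate between $p$ and $q$ from bottom to top.

For $\varepsilon>0$, the result is a piecewise smooth embedded sphere. In the coordinates given by $t$ and the distance to the centre, each corner is a right angle. Round all corners using one fixed profile, suitably reflected, at scale $\varepsilon^2$. For small $\varepsilon$ this gives a continuous family $S_\varepsilon(\xi,d)$ of smooth spheres. It is $\iota$-invariant when $M=\mathbb{RP}^3$, because necks $i$ and $-i$ have different centres.

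Let $\Omega_\varepsilon(\xi,d)$ be the side containing $\Sigma_{-\tau}$. As $\varepsilon\to0$, these sets converge in $L^1$ to sets $\Omega_0(\xi,d)$, and $|S_\varepsilon(\xi,d)|$ converges to a function $\mathbf a(\xi,d)$. Both limits are uniform on $X$.

**Step 2: upper bounds.** At $\varepsilon=0$, each neck has either radius zero or height at most $\tau d/2$. So neck $i$ changes the area by at most $Cr_id-2cr_i^2\le C'd^2-cr_i^2$. With constants independent of $k$,
$$\mathbf a(\xi,d)\le mA-\sum_{|i|\le k}\big(A-|\Sigma_{t_i}|\big)-c\sum_{i\ne0}r_i^2+Ckd^2 .$$
Since the collars are expanding, $A-|\Sigma_t|$ vanishes at $t=0$ and strictly increases with $|t|$ on each side.

Let $\partial'X$ be the union of the closed faces of $X$ other than $Q\times\{0\}$. At a point of $\partial'X$, one of the following holds:

- some $r_i=r_*$;
- $|\xi_0|=1$;
- $\xi_i=-1$ for some $i\ne0$;
- $d=1/k$.

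In the last three cases, some $|y_i|\ge\frac12$. Hence there is $c_*>0$ such that, for all large $k$,
$$\mathbf a\le mA+C/k\ \text{ on }X,\qquad \mathbf a\le mA\ \text{ on }Q\times\{0\},\qquad \mathbf a\le mA-2c_*\ \text{ on }\partial'X. \tag{5.2}$$
Fix such a $k$.

**Step 3: constraints that force area above $mA$.** For small $\rho$, consider the $m$ disjoint slabs
$$\Sigma\times\big((2i-1)\rho,(2i+1)\rho\big),\qquad |i|\le k.$$
For $\Omega\subset S^3$, let $h_i$ be the function of Section 4 in the $i$-th slab. Put
$$v_i(\Omega)=\int h_i\,dA,\qquad v=(v_i)_{i\in I},\qquad\delta(\Omega)=\max_{|i|\le k}\delta(h_i).$$
These quantities are continuous in $L^1$.

Suppose $\Omega$ is a side of an element of $\mathcal S$. If $M=\mathbb{RP}^3$, then $h_{-i}(\iota x)=-h_i(x)$ almost everywhere. So in both cases $v=0$ implies $v_i=0$ for all $|i|\le k$.

Choose $\rho$ so small that Lemma 4.1 applies, that $e^{-C(m\rho)^3}mA>mA-c_*$, and that
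$$\eta:=e^{-C(m\rho)^3}\Big(mA+\frac{c\rho^2}{|\log\rho|}\Big)-mA>0 .$$
This is possible because $m$ is fixed. Applying Lemma 4.1 in each slab and using (5.1), we obtain
$$\delta(\Omega)\le2\theta\ \Longrightarrow\ |\partial\Omega|>mA-c_*, \tag{5.3}$$
$$v(\Omega)=0\text{ and }\delta(\Omega)=\theta\ \Longrightarrow\ |\partial\Omega|\ge mA+\eta. \tag{5.4}$$

We also take $\rho$ small enough that, at $d=\varepsilon=0$, the equations $t_i=2i\rho$ have a solution $\xi^*$ in the interior of $Q$. This solution is unique, and $\xi_i^*<0$ for $i\ne0$. The map $\xi\mapsto(t_i)_{i\in I}$ is a local homeomorphism at $\xi^*$.

**Step 4: a degree computation.** Define
$$G_\varepsilon=\big(v(\Omega_\varepsilon),\ \delta(\Omega_\varepsilon)-\theta\big):\ \partial X\to\mathbb R^I\times\mathbb R .$$
We determine the preimage under $G_0$ of the ray $\{0\}\times(-\infty,0]$.

By (5.2) and (5.3), $\delta(\Omega_\varepsilon)>2\theta$ on $\partial'X$ for small $\varepsilon>0$. So $\delta(\Omega_0)\ge2\theta$ there, and the preimage lies in $Q\times\{0\}$.

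On that face, every neck has zero radius or zero height. Within the neighbourhood, $\Omega_0$ is therefore a union of horizontal layers whose interfaces are among the levels $t_i$. In particular, each $h_i$ is constant.

If $\delta(\Omega_0)\le\theta$, then $|h_i|<\rho$ for all $i$, so each of the $m$ slabs contains one of the $m$ levels. The $i$-th slab then contains exactly the level $t_i$, and
$$v_i=\pm A\,(t_i-2i\rho),$$
with a sign depending only on $i$.

Thus the preimage of the ray is the single point $(\xi^*,0)$. At this point $G_0=(0,-\theta)$, and $v$ is a local homeomorphism from $\partial X$ to $\mathbb R^I$. Consequently $G_0$ avoids the origin and has degree $\pm1$ about it. By uniform convergence, the same holds for $G_\varepsilon$ when $\varepsilon$ is small.

**Step 5: min-max.** Fix such an $\varepsilon>0$, small enough that also
$$|S_\varepsilon|<mA+\eta\ \text{ on }\partial X,\qquad |S_\varepsilon|\le mA+2C/k\ \text{ on }X.$$
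Put $\Phi=\pi(S_\varepsilon)$, and let $\Phi':X\to\mathcal S$ be any continuous family agreeing with $\Phi$ on $\partial X$.

Since $X$ is simply connected and $\partial X$ is connected, we can choose sides $\Omega'$ of $\Phi'$ continuously, with $\Omega'=\Omega_\varepsilon$ on $\partial X$. By Step 4, the map $(v(\Omega'),\delta(\Omega')-\theta)$ vanishes somewhere in $X$. At that point $|\partial\Omega'|\ge mA+\eta$, by (5.4).

The relative min-max value of $\Phi$, with areas measured in $S^3$, therefore lies in $[mA+\eta,\ mA+2C/k]$. It exceeds the maximum area on $\partial X$. Apply (T1) and divide by the degree of $\pi$. ∎

## 6. Closing up a core with bounded widths

**Proposition 6.1.** *Let $N$ be a domain, and let $M$ be obtained by filling in its boundary spheres with balls. There are metrics $g_j$ on $M$ and open sets $N_j$ exhausting $\operatorname{int}N$, with $g_j=g$ on $N_j$, such that:*

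1. *for every $\Lambda$ and all sufficiently large $j$, every $g_j$-minimal surface of area at most $\Lambda$ lies in $N_j$;*
2. *$\sup_jL_{k_*}(g_j)<\infty$.*

*Proof.* If $\partial N=\emptyset$, take $g_j=g$ and $N_j=N$. Otherwise, perform the following construction at each boundary sphere $S$.

**The metrics.** Write the collar as $S\times[-\tau,0]$. By (3.1),
$$g=e^w\bar g,\qquad\bar g=\bar\varphi^2dt^2+\gamma_t,$$
where $w=O(t^2)$, and $w>0$ and $\partial_tw<0$ for $t<0$. Extend $w$ smoothly over $N$, and set $\bar g=e^{-w}g$ on $N$.

By Moser's theorem, $S$ has a round metric $\gamma$ with area form $dA$. Let $R$ be its radius. Extend $\bar\varphi>0$ and $\gamma_t$ smoothly to all $t\ge0$, keeping the area form of $\gamma_t$ equal to $dA$, so that $\bar\varphi=1$ and $\gamma_t=\gamma$ for $t\ge1$. This gives a smooth manifold $(N_\infty,\bar g)$ with cylindrical ends. All level spheres of $t$ are $\bar g$-minimal.

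Form $M$ by attaching $S\times[0,3]$ to $N$ and collapsing $S\times\{3\}$ to a point, with $3-t$ as radial coordinate. Choose the following smooth functions of one variable.

- $F$ equals $1$ for $t\le2$, satisfies $F'<0$ on $(2,3]$, and equals $(3-t)/R$ near $3$.
- $\zeta_0\ge0$ is nonzero and supported in $(1,2)$.
- $\chi$ is nonincreasing, equals $1$ on $(-\infty,-2]$, and vanishes on $[-1,\infty)$.
- $\beta_j\ge0$ is supported in $[-3/j,5/2]$ and satisfies $\beta_j'>0$ on $(-3/j,9/4]$. It is scaled down so that $\|\beta_j\|_{C^1}\le1/j$ and $2F'/F-\beta_j'<0$ on $[9/4,3)$.

For large $j$, define on the ball $\{t\ge-\tau\}$
$$\bar g_j=(\bar\varphi+j\zeta_0)^2dt^2+F^2\gamma_t,\qquad u_j=\chi(jt)\,w-\beta_j(t),\qquad g_j=e^{u_j}\bar g_j ,$$
where $\chi(jt)w$ means $0$ for $t\ge0$. Elsewhere put $\bar g_j=\bar g$, $u_j=w$ and $g_j=g$. Let $N_j$ be the complement of the balls $\{t\ge-3/j\}$. Then $g_j=g$ on $N_j$.

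The manifolds $(M,\bar g_j)$ consist of fixed pieces joined by longer and longer round cylinders. They have uniformly bounded geometry and, based in $N$, converge to $(N_\infty,\bar g)$. The functions $u_j$ are uniformly bounded in $C^1$. Since $w=O(t^2)$, they converge locally in $C^1$ to the function $u_\infty$ equal to $w$ on $N$ and to $0$ on the ends.

**Proof of 1.** The level spheres have $g_j$-area element $e^{u_j}F^2dA$. Its logarithmic derivative in $t$ is
$$j\chi'(jt)\,w+\chi(jt)\,\partial_tw-\beta_j'+2F'/F,$$
which is negative for $-\tau\le t<3$. By the maximum principle at a minimum of $t$, no closed $g_j$-minimal surface lies in a ball $\{t\ge-\tau\}$.

Suppose that, along a subsequence, there are $g_j$-minimal surfaces $\Gamma_j\not\subset N_j$ of area at most $\Lambda$. Each meets the complement of the balls $\{t\ge-\tau\}$. Their $\bar g_j$-mean curvatures are bounded by $|\nabla u_j|$, so the monotonicity formula bounds their diameters.

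By Allard's compactness theorem and monotonicity, a subsequence converges as varifolds and in Hausdorff distance. The limit is an integral varifold $V$ in $N_\infty$, stationary for $e^{u_\infty}\bar g$. Its support is compact and connected. It meets $\{t\ge0\}$, and it is not contained in $\{t>-\tau\}$.

Let $T\ge0$ be the largest value of $t$ on the support, over all ends. The support touches a sphere $\{t=T\}$ from one side.

- If $T>0$, the metric near that sphere is the smooth metric $\bar g$, and the sphere is minimal.
- If $T=0$, then $V$ is supported in $N$, where $e^{u_\infty}\bar g$ agrees with $g$ to first order. So $V$ is stationary for any smooth extension of $g$, and again the sphere is minimal.

By (T6) and connectedness, the support of $V$ equals this sphere. This is a contradiction.

**Proof of 2.** By the disc theorem, we may identify $M$ with its round model $(M,g_{\rm rd})$ so that each ball $\{t\ge0\}$ is a small round ball with concentric level spheres. Then
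$$g_j\le C\big(g_{\rm rd}+j^2\zeta_0^2dt^2\big),$$
with $C$ independent of $j$. By the coarea formula, every surface $P$ satisfies
$$|P|_{g_j}\le C|P|_{g_{\rm rd}}+Cj\sum_{\text{balls}}\int_1^2\operatorname{length}_{g_{\rm rd}}\big(P\cap\{t=c\}\big)\,dc . \tag{6.1}$$
We deform the sweepout (2.1) so that the first term stays bounded and the integrals become arbitrarily small.

Lift one of the balls to $S^3$, with centre $o$. Write
$$x=s\,o+\sqrt{1-s^2}\,y,\qquad y\in S^2\subset o^\perp\cong\mathbb R^3.$$
The ball is $\{s\ge s_0\}$, and $\{1\le t\le2\}$ is $\{s_1\le s\le s_2\}$. Fix $s_3\in(s_2,1)$. Let
$$\zeta(s)=\exp\Big(-\frac1{(s-s_0)(s_3-s)}\Big)$$
on $(s_0,s_3)$, and let $\zeta=0$ elsewhere.

For a parameter $a$ in (2.1), let $n=(n_1,n_2,n_3)$ be the projection of $a'$ to $o^\perp$. Put $q_n(s)=n_1+n_2s+n_3s^2$, and consider the smooth flow
$$\dot s=0,\qquad\dot y=\zeta(s)\,q_n(s)\,\big(n-\langle n,y\rangle y\big).$$
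It depends smoothly on $a$ and is unchanged under $a\mapsto-a$.

Do this in one lift of each ball, and extend $\iota$-equivariantly if $M=\mathbb{RP}^3$. Let $S_a^K$ be the image of $S_a$ at time $K\ge0$. The family $a\mapsto\pi(S_a^K)$ is homotopic to the standard one, so it is a $k_*$-sweepout.

If $n\ne0$, the flow moves $y$ along the meridians through $\pm n/|n|$. In time $K$, it increases $\operatorname{artanh}\langle n/|n|,y\rangle$ by $K\zeta(s)|n|q_n(s)$. If $n=0$, it is the identity.

In particular, the family $\{S_a^K\}_{a,K}$ is definable in the real exponential field, which is o-minimal [Wi]. So the number of components of the intersection of $S_a^K$ with a great circle is bounded independently of $a$, $K$ and the circle. Crofton's formula gives
$$\sup_{a,K}|S_a^K|_{g_{\rm rd}}<\infty. \tag{6.2}$$

Let $\ell(a,K,s)$ be the round length of the level set of $S_a^K$ at height $s$. It is at most $2\pi$ for almost every $s$. We claim that
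$$\sup_a\int_{s_1}^{s_2}\ell(a,K,s)\,ds\to0\qquad\text{as }K\to\infty. \tag{6.3}$$

For $n\ne0$, put
$$z_a(s)=-\frac{a_0+s\langle a',o\rangle}{|n|\sqrt{1-s^2}} .$$
The level set is empty if $|z_a(s)|>1$. If $|z_a(s)|<1$, then
$$\ell(a,K,s)\le2\pi\operatorname{sech}\big(\operatorname{artanh}z_a(s)+K\zeta(s)|n|q_n(s)\big). \tag{6.4}$$

Take any sequences $a_l\to a$ and $K_l\to\infty$.

- Suppose $n(a)\ne0$. For all but finitely many $s$, we have $q_n(s)\ne0$ and $|z_a(s)|\ne1$. For each such $s$, either the level sets are eventually empty, or their lengths tend to zero by (6.4).
- Suppose $n(a)=0$. Then $a'=\pm o$, so $a_0+s\langle a',o\rangle\ne0$ for all but one $s$. For each such $s$, the level sets are eventually empty.

Dominated convergence and compactness of the parameter space prove (6.3).

For each $j$, choose $K$ so large that the second term of (6.1) is at most $1$ for every $P=\pi(S_a^K)$. By (6.2), this bounds $L_{k_*}(g_j)$ independently of $j$. ∎

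## 7. Proofs of the theorems

Let $N$ be a core, and let $g_j$ be the metrics of Proposition 6.1.

### Proof of Theorem 3.3, part 1

Since all collars are expanding, $\lambda\le0$ on $\mathcal F$. Suppose $\lambda(\Gamma)=0$ for some $\Gamma\in\mathcal F$. Let $A_1,\dots,A_l$ be the areas of the members of $\mathcal M(N)$.

For large $j$, we have $g_j=g$ on a fixed neighbourhood of $\Gamma$. By (3.2), Proposition 5.1 applies in $(M,g_j)$, with $C_1$ and $m_0$ independent of $j$.

Given an odd $m\ge m_0$, choose $j$ so large that Proposition 6.1(1) holds for $\Lambda=m|\Gamma|+C_1$. The surfaces produced by Proposition 5.1 then belong to $\mathcal M(N)$. They are pairwise disjoint, so by Lemma 3.2 there is only one. Thus, for every odd $m\ge m_0$,
$$\big(m|\Gamma|,\ m|\Gamma|+C_1/m\big]\cap A_i\mathbb Z\ne\emptyset\quad\text{for some }i. \tag{7.1}$$

Let $m_1$ be large and odd. Among the $l+1$ integers $m_1,m_1+2,\dots,m_1+2l$, two of them, say $m<m'$, use the same $i$ in (7.1). Then
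$$\operatorname{dist}\big((m'-m)|\Gamma|,\ A_i\mathbb Z\big)\le C_1/m_1 .$$
The left side takes only finitely many values, since $m'-m\le2l$. It therefore vanishes once $m_1$ is large.

It follows that $m|\Gamma|\in\frac{A_i}{m'-m}\mathbb Z$. So any element of $A_i\mathbb Z$ exceeding $m|\Gamma|$ exceeds it by at least $A_i/(2l)$. For large $m_1$, this contradicts (7.1). ∎

### Proof of Theorem 3.3, part 2

Let $\Lambda=1+\sup_jL_{k_*}(g_j)$, which is finite by Proposition 6.1(2). Fix $\hat g=g_j$ with $j$ so large that Proposition 6.1(1) holds for this $\Lambda$. We separate the widths by a local change of metric, in the spirit of [IMN].

Choose a smooth function $\psi:M\to[0,1]$ that equals $1$ on a small ball $B$ and whose support misses all members of $\mathcal M(N)$. Put $\hat g_s=(1-s\psi)\hat g$.

For all small $s\ge0$, every $\hat g_s$-minimal sphere or projective plane of area at most $\Lambda$ misses $\operatorname{spt}\psi$. Otherwise (T4) would give a $\hat g$-minimal one of area at most $\Lambda$ meeting $\operatorname{spt}\psi$. That is impossible, because it would belong to $\mathcal M(N)$. Hence all these surfaces belong to $\mathcal M(N)$, and $\hat g_s=g$ near each of them.

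Let $1\le k\le k_*$, and consider a homotopy class of $k$-sweepouts whose $\hat g_s$-min-max value is at most $\Lambda$. By (T2) and Lemma 3.2, that value is $n|\Gamma|$ for a single $\Gamma\in\mathcal F$. By part 1 and (T2), $n=1$.

The width $L_k(\hat g_s)<\Lambda$ is an infimum of such values, and $\mathcal F$ is finite. Therefore
$$L_k(\hat g_s)\in\{|\Gamma|:\Gamma\in\mathcal F\}. \tag{7.2}$$
If $M=\mathbb{RP}^3$, then (T3) gives (7.2) for $k=0$ as well. So in both cases (7.2) holds for the four indices $k_*-3\le k\le k_*$.

We have $(1-s)L_k(\hat g)\le L_k(\hat g_s)\le L_k(\hat g)$. Since the set in (7.2) is finite, $L_k(\hat g_s)=L_k(\hat g)$ for small $s>0$.

Every surface $S$ satisfies $|S|_{\hat g_s}\le|S|_{\hat g}-s|S\cap B|_{\hat g}$. Lemma 2.1 now gives
$$L_k(\hat g)=L_k(\hat g_s)\le L_{k+1}(\hat g)-cs\qquad(k_*-3\le k<k_*).$$
The four widths are therefore distinct, and each is the area of a member of $\mathcal F$. ∎

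### Proof of Theorem A

A minimal projective plane exists by (T3). If $\mathcal M(\mathbb{RP}^3)$ is infinite, one of the two alternatives holds. Otherwise, Lemma 3.1 gives a core. By Theorem 3.3, its interior contains four minimal projective planes if it is a punctured $\mathbb{RP}^3$, and four minimal spheres if it is a punctured $S^3$. ∎

### Proof of Theorems B and C

Both $S^3$ and a ball with strictly stable minimal boundary are domains, and neither contains a projective plane. If $\mathcal M$ is infinite, there is nothing to prove. Otherwise, Lemma 3.1 and Theorem 3.3 give four minimal spheres in the interior. This proves Theorem B and the first statement of Theorem C(1). Applying that statement on both sides of a strictly stable sphere gives $4+1+4=9$ spheres.

For Theorem C(2), suppose $\mathcal M(S^3)$ is finite, and take the core $N$ from Lemma 3.1. A boundary component of $N$ would be a minimal sphere disjoint from the four in its interior. So $N=S^3$. By Theorem 3.3(1), every minimal sphere is then unstable, contrary to the hypothesis. ∎
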